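\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\title{The first $L^2$-Betti number of the free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\sa}{\mathrm{sa}}
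\newcommand{\dd}{\mathrm{d}}
\newcommand{\bone}{\beta_1^{(2)}}
\newcommand{\T}{^{\mathsf{T}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\begin{abstract}
We study the $L^2$-homology of von Neumann algebras defined by Connes and Shlyakhtenko, treating the construction of derivations as an extension problem in the manner of the model theory of fields with operators. We prove that the first $L^2$-Betti number of every free group factor is infinite. We show that Voiculescu's free difference quotients extend to derivations defined on the whole factor, with values in the affiliated operators. It also follows that the unitary group of a free group factor has a discontinuous homomorphism into a Polish group.

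These results come from a general inequality between free entropy dimension and $L^2$-homology, which rests on a version of Sard's theorem for approximate zeros of polynomials in many variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a field of characteristic zero, however large, a derivation can be prescribed at will on a tuple of algebraically independent elements. The reason is geometric: when a variety projects dominantly onto an affine space, so does its tangent space at a generic point. Model theory has turned this principle into an axiom scheme for existentially closed differential fields \cite{PP98}, parallel to the one for fields with a generic automorphism \cite{CH99}.

The same extension problem arises for von Neumann algebras. Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $\cU$ be the algebra of operators affiliated with $M\mathbin{\bar\otimes}M\op$. By a \emph{derivation} of $M$ we mean a linear map $D\colon M\to\cU$, defined everywhere and subject to no continuity requirement, such that
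\[D(ab)=(a\otimes 1)D(b)+(1\otimes b\op)D(a).\]
It is \emph{inner} if $D(a)=(a\otimes1-1\otimes a\op)\xi$ for some fixed $\xi\in\cU$. Connes and Shlyakhtenko \cite{CS05} attached $L^2$-Betti numbers $\beta_k^{(2)}$ to $M$ and to each of its weakly dense $*$-subalgebras, and Thom \cite{Tho08} showed that $\bone(M)$ is the dimension of the module of derivations modulo the inner ones. For a group algebra one recovers the $L^2$-Betti numbers of the group, so that $\bone(\C\F_n)=n-1$ for the free group $\F_n$. The main problem left by \cite{CS05} is to determine what happens on passing from $\C\F_n$ to the von Neumann algebra $L(\F_n)$: does the value $n-1$ persist, and is $\bone(L(\F_n))$ even non-zero?

For derivations that are continuous from the norm topology to the measure topology, the answer is known. After results of Thom \cite{Tho08} and Alekseev--Kyed \cite{AK15} on several classes of factors, Alekseev \cite{Ale13} proved that such derivations are inner for the free group factors, and Popa--Vaes \cite{PV15} proved it for all $\mathrm{II}_1$ factors. A non-inner derivation therefore cannot be obtained from $\C\F_n$ by continuous extension. It must nevertheless respect every polynomial identity that holds between elements of $L(\F_n)$. To our knowledge, no $\mathrm{II}_1$ factor was known to admit one.

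In this paper we solve the problem.

\begin{theorem}[See Theorem \ref{thm:free}]
For every $2\leq n\leq\infty$ we have $\bone(L(\F_n))=\infty$. The same holds for every free product of two diffuse, Connes embeddable tracial von Neumann algebras with separable preduals.

Moreover, if $n$ is finite and $x_1,\dots,x_n$ are free semicircular generators of $L(\F_n)$, then for all $\xi_1,\dots,\xi_n\in\cU$ there is a derivation $D$ of $L(\F_n)$ with $D(x_i)=\xi_i$.
\end{theorem}

Thus the invariant of Connes and Shlyakhtenko does not vanish identically on $\mathrm{II}_1$ factors, it differs from its continuous version, and the formula $\bone(L(\Gamma))=\bone(\Gamma)$ is false.

Our plan has a parallel in the work of Berenstein, Henson and Ibarluc\'ia \cite{BHI} on existentially closed measure-preserving actions of free groups. They take the scheme for generic automorphisms, which reduces an extension problem to conditions on a finite configuration, and carry it over to metric structures by letting those conditions hold up to an error, under a control that does not depend on the model. We do this for the differential form of the scheme. A configuration is now a finite system of identities $P(x,y)=0$, where $x$ is the tuple on which the derivation is prescribed and $y$ is any other tuple from $M$. The variety is replaced by the set of matrices that imitate $(x,y)$ up to a small error, and dominance is measured by Voiculescu's free entropy dimension $\delta_0(x:y)$ of $x$ in the presence of $y$. The estimates needed here are of a different nature from those of \cite{BHI}.

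Write $\delta_0(x:M)$ for the infimum of $\delta_0(x:y)$ over all $y$, and $\Delta(x:M)$ for the dimension of the module spanned by the differentials of the entries of $x$ (see Definitions~\ref{d:Delta} and~\ref{d:delta}). The general result is the following.

\begin{theorem}[See Theorem \ref{thm:main}]
For every finite self-adjoint tuple $x$ in a tracial von Neumann algebra $M$,
\[\delta_0(x:M)\leq\Delta(x:M)\leq\bone(M)+1.\]
\end{theorem}

Connes and Shlyakhtenko bounded free entropy dimension by a number $\Delta(x)$ attached to the tuple $x$ alone. That bound does not apply to $\bone(M)$, because the homology classes it counts might die when further elements of $M$ are adjoined. Sharper estimates of entropy by the rank of a Jacobian were obtained by Jung \cite{Jun16} and Shlyakhtenko \cite{Shl21} (see also \cite{HJK24}), under a hypothesis on Fuglede--Kadison determinants. These too concern the whole tuple occurring in the identities. What we need is a bound on the \emph{projection} of the set of approximate solutions, with no information on how $y$ depends on $x$.

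This is a statement of the type of Sard's theorem, and we prove it in Section~\ref{s:sard}. For polynomials in a fixed number of variables, bounds on near-critical values go back to Yomdin \cite{Yom83}. In our situation the number of variables tends to infinity, and the constant must be at most exponential in it. We obtain such a constant by introducing Lagrange multipliers and combining B\'ezout's theorem with the classical fact that a generating function defines a Lagrangian submanifold \cite{Hor71}. Sections~\ref{s:differentials} and~\ref{s:main} deduce the inequality from it.

In Section~\ref{s:continuity} we observe that if $\bone(M)$ is finite, then the finite configurations give an analytic definition of each derivation. Together with the theorem of Popa and Vaes, this yields a dichotomy.

\begin{theorem}[See Theorem \ref{thm:dichotomy}]
If $M$ is a $\mathrm{II}_1$ factor with separable predual, then $\bone(M)$ is either $0$ or $\infty$.
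\end{theorem}

Section~\ref{s:cases} treats free products, and more generally factors having an existentially closed subalgebra of free entropy dimension greater than one. Section~\ref{s:unitary} gives an application to automatic continuity. Every homomorphism into a Polish group is continuous when its domain is the automorphism group of a standard atomless probability space \cite{BBM13}, the full group of an ergodic measure-preserving equivalence relation \cite{KT10}, or the unitary group of $\ell^2$ \cite{Tsa13}. Dowerk and Thom \cite{DT19} proved the same for projective unitary groups of separable $\mathrm{II}_1$ factors, provided that the target has small invariant neighborhoods. That proviso cannot be removed:

\begin{theorem}[See Theorem \ref{thm:unitary}]
For $2\leq n\leq\infty$, the unitary group and the projective unitary group of $L(\F_n)$ have discontinuous homomorphisms into a Polish group.
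\end{theorem}

Our method says nothing about the hyperfinite $\mathrm{II}_1$ factor $\cR$, in which free entropy dimension never exceeds one, nor about homology in higher degrees.

\begin{question}
Is $\bone(\cR)$ equal to $0$ or to $\infty$? Does $\beta_k^{(2)}(L(\F_2))$ vanish for $k\geq2$?
\end{question}

We assume familiarity with finite von Neumann algebras and with the basic facts about random matrices, for which see \cite{AGZ10}. For dimension theory we refer to \cite{Luc02}. No knowledge of model theory is needed to follow the proofs. A \emph{tuple} in a von Neumann algebra will always be a finite tuple of self-adjoint elements.

\noindent\hrulefill

\section{Approximate critical zeros}\label{s:sard}

Throughout this section we work in Euclidean spaces, with norm $|\cdot|$ and Lebesgue measure $\vol$. We write $V_a$ for the volume of the unit ball of $\R^a$, with $V_0=1$. Since a product of unit balls contains the unit ball, $V_rV_{a-r}\geq V_a$ for $0\leq r\leq a$. Besides the usual theorem of Sard, we need two classical facts: the real form of B\'ezout's theorem \cite[\S11.5]{BCR98}, and the change of variables formula.

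\begin{fact}\label{f:classical}\
\begin{enumerate}
\item A system of $m$ real polynomial equations of degree at most $g$ in $m$ unknowns has at most $g^m$ solutions at which its Jacobian matrix is invertible.
\item Let $\psi\colon\Sigma\to\R^m$ be a smooth map on an $m$-dimensional manifold, and let $\nu(u)$ be the number of regular points of $\psi$ in $\psi^{-1}(u)$. Then
\[\vol\psi(\Sigma)\leq\int_{\R^m}\nu(u)\,\dd u=\int_\Sigma|\dd\psi_1\wedge\dots\wedge\dd\psi_m|.\]
\end{enumerate}
\end{fact}

For a sufficiently generic function $F(x,w)$ with $x\in\R^a$, the points $(x,\nabla_xF)$ at which $\nabla_wF=0$ form a Lagrangian submanifold of $\R^a\times\R^a$, which has dimension $a$. The next lemma adds an error term to this statement. It is important that the bound does not involve the coefficients of $F$.

\begin{lem}\label{l:lagrangian}
Let $1\leq a\leq\ell$, $g\geq2$ and $\epsilon>0$, and let $F$ be a real polynomial of degree at most $g$ on $\R^\ell=\R^a\times\R^{\ell-a}$. Let $L$ be the set of pairs $(s,t)\in\R^a\times\R^a$ with $|t|\leq1$ for which there is $z=(x,w)\in\R^\ell$ satisfying
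\[|z|\leq1,\qquad|s-x|\leq\epsilon,\qquad|\nabla F(z)-(t,0)|\leq\epsilon.\]
Then $\vol L\leq(8g)^{3\ell}\,\epsilon^a\,V_a^2$.
\end{lem}
\begin{proof}
The set $L$ is compact, hence measurable. On the space $\R^{2a+\ell}$ of all triples $(s,t,z)$, with $z=(x,w)$, consider the two polynomial maps into $\R^{\ell+a}$ given by
\[q=(z,\ t),\qquad p=\bigl(\nabla F(z)-(t,0),\ s-x\bigr).\]
By the symmetry of the Hessian, $\sum_j\dd z_j\wedge\dd(\partial F/\partial z_j)=0$. Hence
\[\sum_{j=1}^{\ell+a}\dd q_j\wedge\dd p_j=-\sum_{i=1}^a\dd x_i\wedge\dd t_i+\sum_{i=1}^a\dd t_i\wedge(\dd s_i-\dd x_i)=\sum_{i=1}^a\dd t_i\wedge\dd s_i.\]
Taking $a$-th exterior powers and dividing by $a!$, we obtain
\begin{equation}\label{eq:forms}
\bigwedge_{i=1}^a(\dd t_i\wedge\dd s_i)=\sum_I\ \bigwedge_{j\in I}(\dd q_j\wedge\dd p_j),
\end{equation}
where $I$ ranges over the subsets of $\{1,\dots,\ell+a\}$ of size $a$.

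We now choose a manifold of dimension $2a$ that covers $L$ and is defined by equations of low degree. Let
\[\phi(s,t,z)=|z|^2+\epsilon^{-2}|p(s,t,z)|^2,\]
a polynomial of degree at most $2g$. By Sard's theorem, the map $\nabla_z\phi\colon\R^{2a+\ell}\to\R^\ell$ has a regular value $h$ with $|h|\leq1$. Then
\[\Sigma=\{(s,t,z):\nabla_z\phi=h,\ |q|<4,\ |p|<4\epsilon\}\]
is a smooth manifold of dimension $2a$, possibly empty.

Let $(s,t)\in L$. The function $z\mapsto\phi(s,t,z)-\langle h,z\rangle$ tends to infinity with $|z|$, so it attains its minimum at some point $z_0$, where $\nabla_z\phi=h$. Evaluating it at a point $z$ witnessing that $(s,t)\in L$, we see that the minimum is at most $1+2+1=4$. Therefore
\[|z_0|^2-|z_0|+\epsilon^{-2}|p(s,t,z_0)|^2\leq4.\]
This gives $|z_0|<3$ and $|p(s,t,z_0)|<3\epsilon$, and so $(s,t,z_0)\in\Sigma$. Thus $L$ is contained in the image of $\Sigma$ under $(s,t,z)\mapsto(s,t)$. By Fact~\ref{f:classical}(2) and \eqref{eq:forms},
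\begin{equation}\label{eq:sum}
\vol L\leq\sum_I\int_\Sigma\Bigl|\bigwedge_{j\in I}(\dd q_j\wedge\dd p_j)\Bigr|.
\end{equation}

Fix $I$, and let $\psi=\bigl((q_j)_{j\in I},(p_j)_{j\in I}\bigr)$. The set $\psi(\Sigma)$ lies in the product of two balls of $\R^a$, of radii $4$ and $4\epsilon$. A regular point of $\psi|_\Sigma$ over $u\in\R^{2a}$ is a solution of
\[\nabla_z\phi=h,\qquad\psi=u,\]
a system of $\ell+2a$ equations of degree at most $2g$ in $\ell+2a$ unknowns. Its Jacobian is invertible at that point, because the differential of $\psi$ is injective on the tangent space of $\Sigma$, which is the kernel of the differential of $\nabla_z\phi$. By both parts of Fact~\ref{f:classical}, each integral in \eqref{eq:sum} is then at most $(2g)^{\ell+2a}16^a\epsilon^aV_a^2$. There are at most $2^{\ell+a}$ sets $I$, and since $a\leq\ell$,
\[2^{\ell+a}(2g)^{\ell+2a}16^a\leq(512g^3)^\ell=(8g)^{3\ell}.\qedhere\]
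\end{proof}

\begin{defin}\label{d:critical}
Let $P\colon\R^a\times\R^b\to\R^c$ be a polynomial map, let $0\leq r\leq a$ be an integer, and let $0<\epsilon\leq1$. A point $z\in\R^a\times\R^b$ is an \emph{$(r,\epsilon)$-critical zero} of $P$ if:
\begin{enumerate}
\item $|z|\leq1/2$ and $|P(z)|\leq\epsilon/4$;
\item there is a subspace $E\subseteq\R^a$ of dimension $r$ such that, for every $t\in E$, some $v\in\R^c$ satisfies
\[|v|\leq|t|\quad\text{and}\quad|P'(z)\T v-(t,0)|\leq\tfrac{\epsilon}{2}|t|.\]
\end{enumerate}
\end{defin}

Informally, at such a point the linearized equations impose $r$ independent conditions on the first $a$ coordinates. The subspace $E$ may depend on $z$ in any way.

\begin{theorem}\label{thm:sard}
Let $a\geq1$ and $g\geq2$, and let $P\colon\R^a\times\R^b\to\R^c$ have degree less than $g$. Suppose that $(x_1,y_1),\dots,(x_K,y_K)$ are $(r,\epsilon)$-critical zeros of $P$, with $|x_i-x_j|>2\epsilon$ for $i\neq j$. Then
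\[K\leq(16g)^{3(a+b+c)}\,\epsilon^{r-a}.\]
\end{theorem}
\begin{proof}
Let $\ell=a+b+c$, and let $L$ be the set of Lemma~\ref{l:lagrangian} for the polynomial $F(x,y,v)=\langle v,P(x,y)\rangle$. Note that $\nabla F(x,y,v)=\bigl(P'(x,y)\T v,\ P(x,y)\bigr)$.

Let $E_j$ be the subspace attached to $(x_j,y_j)$. Let $L_j$ be the set of pairs $(s,t'+t'')$ such that
\[|s-x_j|\leq\epsilon,\qquad t'\in E_j,\quad|t'|\leq\tfrac12,\qquad t''\in E_j^\perp,\quad|t''|\leq\tfrac\epsilon2.\]
We check that $L_j\subseteq L$. For such a pair we have $|t'+t''|\leq1$. If $v$ corresponds to $t'$ as in Definition~\ref{d:critical}, then $|(x_j,y_j,v)|\leq1$ and
\[|\nabla F(x_j,y_j,v)-(t'+t'',0,0)|\leq\tfrac\epsilon2|t'|+|t''|+|P(x_j,y_j)|\leq\epsilon,\]
as required. The sets $L_j$ are pairwise disjoint, and
\[\vol L_j=\epsilon^aV_a\cdot2^{-a}\epsilon^{a-r}V_rV_{a-r}\geq2^{-a}\epsilon^{2a-r}V_a^2.\]
By the lemma, $K\leq2^a(8g)^{3\ell}\epsilon^{r-a}\leq(16g)^{3\ell}\epsilon^{r-a}$.
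\end{proof}

\noindent\hrulefill

\section{Differentials and finite configurations}\label{s:differentials}

From now on $(M,\tau)$ is a tracial von Neumann algebra. We write $M^e$ for the algebraic tensor product of $M$ and $M\op$, and $\cN=M\mathbin{\bar\otimes}M\op$ for its weak closure, with trace $\tau\otimes\tau$. Thus $M^e\subseteq\cN\subseteq\cU$. Modules are left modules, and $M$-bimodules are identified with $M^e$-modules. This section reduces the extension of derivations to a condition on finite systems of identities. The arguments are standard; compare \cite{CS05,Tho08}.

The \emph{rank} $\rk A$ of a $k\times m$ matrix $A$ over $\cN$ is the value of $\Tr\otimes\tau\otimes\tau$ on the support projection of $AA^*$. The \emph{dimension} of an $\cN$-module, in the sense of L\"uck, is the supremum of the von Neumann dimensions of its finitely generated projective submodules.

\begin{fact}\label{f:dimension}\
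\begin{enumerate}
\item Dimension is additive on short exact sequences, the dimension of a directed union of submodules is the supremum of their dimensions, and the module generated by the rows of a matrix $A$ has dimension $\rk A$.
\item The $\cN$-module $\cU$ is injective.
\end{enumerate}
\end{fact}

For (1), see \cite[\S6.1]{Luc02}. As for (2), the ring $\cU$ is flat over $\cN$ \cite[Thm.~8.22]{Luc02} and self-injective \cite{Ber82,Tho08}, so the functor $\Hom_\cN(-,\cU)=\Hom_\cU(\cU\otimes_\cN-,\cU)$ is exact. Injectivity is the form of existential closedness that we will use: a system of linear equations that is solvable in an extension of $\cU$ is solvable in $\cU$.

Let $\mathcal I$ be the kernel of the map $M^e\to M$, $a\otimes b\op\mapsto ab$. The map $a\mapsto a\otimes1-1\otimes a\op$ is the universal derivation of $M$: its values generate $\mathcal I$, and every derivation into an $M^e$-module factors uniquely through it. We set
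\[\Omega=\cN\otimes_{M^e}\mathcal I,\qquad\dd a=1\otimes(a\otimes1-1\otimes a\op)\in\Omega.\]
The derivations $D\colon M\to\cU$ then correspond to the $\cN$-linear maps $\varphi\colon\Omega\to\cU$, through $D(a)=\varphi(\dd a)$. Let $\iota\colon\Omega\to\cN$ be induced by the inclusion $\mathcal I\subseteq M^e$. The first $L^2$-homology of $M$ is $\Tor_1^{M^e}(\cN,M)=\ker\iota$, and the definition of \cite{CS05} reads
\[\bone(M)=\dim\ker\iota.\]
In particular,
\begin{equation}\label{eq:Omega}
\dim\Omega\leq\bone(M)+1.
\end{equation}

\begin{defin}\label{d:Delta}
For a tuple $x=(x_1,\dots,x_n)$ in $M$, we let $\Delta(x:M)$ be the dimension of the submodule of $\Omega$ generated by $\dd x_1,\dots,\dd x_n$. Equivalently, $\Delta(x:M)=n-\dim\Rel(x)$, where
\[\Rel(x)=\Bigl\{t\in\cN^n:\sum_it_i\,\dd x_i=0\Bigr\}.\]
\end{defin}

For a non-commutative polynomial $Q$ in self-adjoint variables $Z_i$, the free difference quotient $\partial_iQ$ is defined by linearity from the formula $\partial_iQ=\sum_{Q=AZ_iB}A\otimes B\op$ for monomials. Every derivation satisfies $D(Q(z))=\sum_i\partial_iQ(z)\,D(z_i)$.

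\begin{defin}
A \emph{configuration over $x$} consists of a tuple $y=(y_1,\dots,y_m)$ in $M$, possibly empty, and self-adjoint non-commutative polynomials $P=(P_1,\dots,P_k)$ with $P(x,y)=0$. Its \emph{Jacobian} is the $k\times(n+m)$ matrix $J=(\partial_iP_j(x,y))_{j,i}$ over $M^e$. We split it in two blocks $J=(J_x\ J_y)$ according to the variables, and we set
\[\kappa(y,P)=\rk J-\rk J_y.\]
\end{defin}

\begin{lem}\label{l:relations}
Let $x$ be an $n$-tuple in $M$. A row $t\in\cN^n$ belongs to $\Rel(x)$ if and only if there are a configuration over $x$, with Jacobian $J$, and a row $v$ over $\cN$ such that $vJ=(t,0)$. Consequently,
\[\Delta(x:M)=n-\sup_{(y,P)}\kappa(y,P).\]
\end{lem}
\begin{proof}
Extend $x$ to a family $(z_i)_{i\in S}$ of self-adjoint elements that generates $M$ as an algebra. The ideal of polynomials vanishing at $z$ is spanned by its self-adjoint elements. The derivations of $M$ into an $M^e$-module $B$ correspond to the families $(b_i)_{i\in S}$ in $B$ such that $\sum_i\partial_iQ(z)\,b_i=0$ for every self-adjoint $Q$ in this ideal. By the universal property, $\mathcal I$ is therefore the quotient of the free $M^e$-module on $S$ by the rows $(\partial_iQ(z))_{i\in S}$. By right exactness of the tensor product, $\Omega$ has the same presentation over $\cN$, with generators $\dd z_i$. An element of the module of relations is a combination of finitely many rows, and these involve finitely many variables. This proves the first assertion, and shows that a single configuration serves for any finite subset of $\Rel(x)$.

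Given a configuration, forgetting the first $n$ coordinates maps the row module of $J$ onto the row module of $J_y$. The kernel is $K(y,P)\times\{0\}$ for a submodule $K(y,P)\subseteq\Rel(x)$, which has dimension $\kappa(y,P)$ by additivity. Every finitely generated submodule of $\Rel(x)$ lies in some $K(y,P)$. Hence $\dim\Rel(x)=\sup\kappa(y,P)$.
\end{proof}

\begin{prop}\label{p:extension}\
\begin{enumerate}
\item If $x$ is an $n$-tuple with $\Delta(x:M)=n$, then for all $\xi_1,\dots,\xi_n\in\cU$ there is a derivation $D$ of $M$ with $D(x_i)=\xi_i$.
\item If $\bone(M)>0$, then $M$ has a derivation that is not inner.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A non-zero row has positive rank, so $\dim\Rel(x)=0$ implies $\Rel(x)=0$. Hence $\dd x_i\mapsto\xi_i$ defines an $\cN$-linear map on a submodule of $\Omega$. It extends to $\Omega$ because $\cU$ is injective.

(2) The module $\ker\iota$ contains a non-zero finitely generated projective module, which has a non-zero linear map into $\cN\subseteq\cU$. Extend this map to $\varphi\colon\Omega\to\cU$. Inner derivations correspond to the maps $\omega\mapsto\iota(\omega)\xi$, which vanish on $\ker\iota$. So the derivation given by $\varphi$ is not inner.
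\end{proof}

\noindent\hrulefill

\section{Microstates and the main inequality}\label{s:main}

In this section we apply Theorem~\ref{thm:sard} to the approximate matrix solutions of a configuration. Let $\Mat_N^\sa$ be the space of self-adjoint $N\times N$ matrices, and $\tr$ the normalized trace. With the norm $\|Z\|_2=(\sum_i\tr Z_i^2)^{1/2}$, the space $(\Mat_N^\sa)^p$ is Euclidean of dimension $pN^2$. We use the same notation for tuples in $M$.

Let $z$ be a $p$-tuple in $M$. The set of \emph{microstates} $\Gamma_R(z;l,\gamma,N)$ consists of those $Z\in(\Mat_N^\sa)^p$ whose entries have operator norm at most $R$ and which satisfy
\[|\tr Q(Z)-\tau(Q(z))|<\gamma\]
for all monomials $Q$ of degree at most $l$. For $z=(x,y)$, we let $\Gamma_R(x:y;l,\gamma,N)$ be the projection of this set to the coordinates of $x$. We write $\sep_\epsilon(S)$ for the largest size of a subset of $S$ whose points are at mutual distances greater than $\epsilon$.

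\begin{defin}\label{d:delta}
With the convention $\log0=-\infty$, we set
\[\mathsf P_\epsilon(x:y)=\sup_R\,\inf_{l,\gamma}\,\limsup_{N\to\infty}\frac1{N^2}\log\sep_\epsilon\Gamma_R(x:y;l,\gamma,N),\]
and then
\[\delta_0(x:y)=\limsup_{\epsilon\to0}\frac{\mathsf P_\epsilon(x:y)}{\log(1/\epsilon)},\qquad\delta_0(x:M)=\inf_y\delta_0(x:y),\]
where $y$ ranges over the tuples in $M$. We omit $y$ when it is empty.
\end{defin}

Free entropy dimension in the presence of a tuple is due to Voiculescu \cite{Voi96}. We have taken as our definition the formula by packing numbers found by Jung \cite{Jun03}.

\begin{prop}\label{p:packing}
Let $x$ be an $n$-tuple in $M$, with $n\geq1$, and let $(y,P)$ be a configuration over $x$. There is a constant $C$ such that, for all $0<\epsilon\leq1$,
\[\mathsf P_\epsilon(x:y)\leq\bigl(n-\kappa(y,P)\bigr)\log(1/\epsilon)+C.\]
\end{prop}
\begin{proof}
Say that $y$ has length $m$ and that $P$ consists of $k$ polynomials of degree less than $g$, where $g\geq2$. Write $\kappa=\kappa(y,P)$, and choose $\rho\geq1$ with $\|(x,y)\|_2<\rho/2$. Let $\mu$ and $\nu$ be the spectral measures of $JJ^*$ and $J_yJ_y^*$ with respect to $\Tr\otimes\tau\otimes\tau$. They have total mass $k$, and
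\[\mu\bigl((0,\infty)\bigr)=\rk J,\qquad\nu(\{0\})=k-\rk J_y.\]
Fix $\epsilon$, as well as $R>0$ and $\eta>0$. Choose $\lambda>0$ with $\mu((\lambda^2,\infty))>\rk J-\eta$, and put
\[\epsilon'=\epsilon/(2\rho),\qquad\sigma=\lambda\epsilon'/4.\]

Since the $P_j$ are self-adjoint, they define a real polynomial map $(\Mat_N^\sa)^{n+m}\to(\Mat_N^\sa)^k$ of degree less than $g$. Denote its derivative at $Z$ by $A=(A_x\ A_y)$. Let $\mu_Z$ and $\nu_Z$ be $N^{-2}$ times the counting measures of the eigenvalues of $AA\T$ and $A_yA_y\T$.

The complexification of $A$ is obtained from the matrix $(\partial_iP_j)$ by letting $Q\otimes\tilde Q\op$ act on $\Mat_N(\C)$ as $H\mapsto Q(Z)H\tilde Q(Z)$. This is a $*$-representation, and the trace of that operator is $N^2\tr Q(Z)\tr\tilde Q(Z)$. Hence each moment of $\mu_Z$ or $\nu_Z$ is a fixed polynomial in the traces of monomials in $Z$, and the same polynomial evaluated at $(x,y)$ gives the corresponding moment of $\mu$ or $\nu$. Moreover, when the entries of $Z$ have norm at most $R$, these measures are supported in a compact interval independent of $N$. Thus $\mu_Z\to\mu$ and $\nu_Z\to\nu$ weakly as $l\to\infty$ and $\gamma\to0$, uniformly over $N$ and $Z\in\Gamma_R(x,y;l,\gamma,N)$. The measure of an open set is lower semicontinuous under weak convergence. So we can fix $l$ and $\gamma$ such that every such $Z$ satisfies
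\begin{gather}
\mu_Z\bigl((\lambda^2,\infty)\bigr)>\rk J-\eta,\qquad\nu_Z\bigl((-\infty,\sigma^2)\bigr)>k-\rk J_y-\eta,\label{eq:spectral}\\
\|Z\|_2\leq\rho/2,\qquad\|P(Z)\|_2\leq\lambda\rho\epsilon'/8.\label{eq:small}
\end{gather}

Let $r=\max\{0,\lceil(\kappa-2\eta)N^2\rceil\}$, which is at most $nN^2$ because $\kappa\leq n$. We claim that for each such $Z$, the point $Z/\rho$ is an $(r,\epsilon')$-critical zero of the rescaled map
\[\tilde P(W)=\frac2{\lambda\rho}P(\rho W).\]
The first condition of Definition~\ref{d:critical} is \eqref{eq:small}. For the second, let $H\subseteq(\Mat_N^\sa)^k$ be the intersection of the two spectral subspaces counted in \eqref{eq:spectral}. The ambient space has dimension $kN^2$, so $\dim_\R H\geq r$. For $v\in H$ we have $\|A\T v\|_2\geq\lambda\|v\|_2$ and $\|A_y\T v\|_2\leq\sigma\|v\|_2$. Since $\sigma\leq\lambda/2$, the vector $t=\frac2\lambda A_x\T v$ satisfies $\|t\|_2\geq\|v\|_2$. In particular, these vectors $t$ form a subspace of dimension at least $r$. Finally, $\tilde P'(Z/\rho)=\frac2\lambda A$, so that
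\[\|\tilde P'(Z/\rho)\T v-(t,0)\|_2=\tfrac2\lambda\|A_y\T v\|_2\leq\tfrac{2\sigma}\lambda\|v\|_2\leq\tfrac{\epsilon'}2\|t\|_2.\]
This proves the claim.

Points at distance greater than $\epsilon$ are at distance greater than $2\epsilon'$ after division by $\rho$. Theorem~\ref{thm:sard}, with $(a,b,c)=(nN^2,mN^2,kN^2)$, therefore gives, for every $N$,
\[\frac1{N^2}\log\sep_\epsilon\Gamma_R(x:y;l,\gamma,N)\leq3(n+m+k)\log(16g)+(n-\kappa+2\eta)\log(2\rho/\epsilon).\]
The right-hand side involves neither $R$ nor $\lambda$. Taking the infimum over $l,\gamma$, letting $\eta\to0$, and taking the supremum over $R$, we obtain the statement with $C=3(n+m+k)\log(16g)+n\log(2\rho)$.
\end{proof}

We can now deduce the general theorem.

\begin{theorem}\label{thm:main}
For every $n$-tuple $x$ in a tracial von Neumann algebra $M$,
\[\delta_0(x:M)\leq\Delta(x:M)\leq\bone(M)+1.\]
If $\delta_0(x:M)=n$, then a derivation of $M$ can be prescribed arbitrarily on $x_1,\dots,x_n$.
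\end{theorem}
\begin{proof}
By Proposition~\ref{p:packing}, $\delta_0(x:M)\leq\delta_0(x:y)\leq n-\kappa(y,P)$ for every configuration $(y,P)$ over $x$. The first inequality follows by Lemma~\ref{l:relations}, and the second by \eqref{eq:Omega}. For the last assertion, apply Proposition~\ref{p:extension}(1).
\end{proof}

\begin{rem}
Proposition~\ref{p:packing} has some content already when $y$ is empty. It then says that a tuple satisfying finitely many polynomial identities, with Jacobian $J$, is $(n-\rk J)$-bounded in the sense of Jung \cite{Jun07}. In \cite{Jun16,Shl21,HJK24} this is proved under a positivity assumption on a Fuglede--Kadison determinant of $J$. Here the small singular values cost nothing, because B\'ezout's bound is insensitive to the rescaling of $P$.
\end{rem}

\noindent\hrulefill

\section{Definability and continuity of derivations}\label{s:continuity}

Throughout this section $M$ has separable predual. We give $\cU$ the measure topology, for which it is a complete metrizable topological algebra containing $\cN$ as a dense subset \cite{Nel74}. Convergence in $\|\cdot\|_2$ implies convergence in measure, so $\cU$ is Polish. We regard $M$ and $\cN$ as standard Borel spaces, namely as $F_\sigma$ subsets of their $L^2$-spaces. The algebraic operations are Borel, being $\|\cdot\|_2$-continuous on norm-bounded sets.

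We call a derivation \emph{continuous} if it is continuous from the norm topology of $M$ to the measure topology of $\cU$. The following is the main theorem of Popa and Vaes \cite{PV15}.

\begin{fact}\label{f:PV}
Every continuous derivation of a $\mathrm{II}_1$ factor $M$ into $\cU$ is inner.
\end{fact}

\begin{lem}\label{l:continuity}
If $\dim\Omega<\infty$, then every derivation of $M$ is continuous.
\end{lem}
\begin{proof}
By Fact~\ref{f:dimension}(1), there are self-adjoint elements $s_1,s_2,\dots$ of $M$ whose differentials generate a submodule $\Omega_0$ with $\dim\Omega_0=\dim\Omega$. Since this number is finite, $\dim(\Omega/\Omega_0)=0$.

Let $D$ be a derivation. For $j\geq1$, let $G_j$ be the set of pairs $(a,\xi)\in M_\sa\times\cU$ for which there are a projection $e\in\cN$ of trace greater than $1-1/j$, an integer $p$, and elements $c_1,\dots,c_p\in\cN$ such that
\begin{equation}\label{eq:graph}
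e\,\dd a+\sum_{i\leq p}c_i\,\dd s_i=0\qquad\text{and}\qquad e\xi+\sum_{i\leq p}c_iD(s_i)=0.
\end{equation}
By Lemma~\ref{l:relations}, the first equation holds if and only if there are $y$, $P$ and $v$ with $P(a,s_1,\dots,s_p,y)=0$ and $vJ=(e,c_1,\dots,c_p,0)$. Once $p$, the lengths of $y$ and $P$, and a bound on the degrees are fixed, these conditions and the second equation are Borel in all the variables, including the coefficients of $P$. Hence $G_j$ is analytic.

We claim that $\bigcap_jG_j$ is the graph of $D$ on $M_\sa$. Let $a\in M_\sa$, and consider the left ideal $\mathfrak l=\{t\in\cN:t\,\dd a\in\Omega_0\}$. The module $\cN/\mathfrak l$ embeds in $\Omega/\Omega_0$, so $\dim\mathfrak l=1$. Given $j$, there is thus a finite column $T$ of elements of $\mathfrak l$ with $\rk T>1-1/j$. For small $\lambda>0$, the spectral projection $e=1_{[\lambda,\infty)}(T^*T)$ has trace greater than $1-1/j$. It is a left multiple of $T^*T$, so it belongs to $\mathfrak l$. This gives the first equation of \eqref{eq:graph} for suitable $c_i$. Applying the linear map $\Omega\to\cU$ attached to $D$ gives the second, with $\xi=D(a)$.

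Conversely, if $(a,\xi)\in G_j$, the same linear map shows that $e(\xi-D(a))=0$. The range projection of $\xi-D(a)$ then has trace less than $1/j$. If this holds for all $j$, then $\xi=D(a)$, and the claim is proved.

Now let $(a_i)$ be a sequence in $M_\sa$ that tends to $0$ in norm, and let $B$ be its closed real linear span, a separable Banach space. The inclusion of $B$ in $M$ is Borel, so $D|_B$ has analytic graph, and is therefore a Borel map \cite[Thm.~14.12]{Kec95}. A Borel homomorphism between Polish groups is continuous \cite[Thm.~9.10]{Kec95}. Hence $D(a_i)\to0$. Taking real and imaginary parts, we conclude that $D$ is continuous.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual. Then $\bone(M)\in\{0,\infty\}$. If $\delta_0(x:M)>1$ for some tuple $x$ in $M$, then $\bone(M)=\infty$.
\end{theorem}
\begin{proof}
Suppose $\bone(M)<\infty$. By \eqref{eq:Omega} and Lemma~\ref{l:continuity}, every derivation is continuous, and hence inner by Fact~\ref{f:PV}. Proposition~\ref{p:extension}(2) gives $\bone(M)=0$. The second assertion follows from the first and Theorem~\ref{thm:main}.
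\end{proof}

\noindent\hrulefill

\section{Free products and existentially closed subalgebras}\label{s:cases}

It remains to bound $\delta_0(x:M)$ from below. This is where the error terms pay off. An exact identity $P(x,y)=0$ is destroyed if $y$ is replaced by an approximation, but the microstates hardly change. More precisely, if the traces of the monomials of degree at most $l$ in $(x,y)$ and in $(x,y')$ differ by less than $\gamma/2$, then
\begin{equation}\label{eq:perturb}
\Gamma_R(x:y';l,\gamma/2,N)\subseteq\Gamma_R(x:y;l,\gamma,N).
\end{equation}
The microstate arguments of this section go back to Voiculescu \cite{Voi96,Voi98}. We include them in the form that we need.

\begin{lem}\label{l:kaplansky}
Let $x,w$ be tuples in $M$ and let $y$ be a tuple in $W^*(x,w)$, all with entries of norm at most $R$. For all $l,\gamma$ there are $l',\gamma'$ such that, for every $N$,
\[\Gamma_R(x:w;l',\gamma',N)\subseteq\Gamma_R(x:y;l,\gamma,N).\]
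\end{lem}
\begin{proof}
Let $\mathcal C$ be the universal unital $C^*$-algebra generated by self-adjoint elements of norm at most $R$, one for each entry of $(x,w)$. Its elements can be evaluated at $(x,w)$ and at any microstate $(X,W)$. By Kaplansky's density theorem, there is a tuple $f$ of self-adjoint elements of $\mathcal C$, of norm at most $R$, such that the traces of the monomials of degree at most $l$ in $(x,f(x,w))$ are within $\gamma/2$ of those in $(x,y)$. These finitely many monomials are elements of $\mathcal C$, hence norm limits of polynomials. So for suitable $l',\gamma'$, every $(X,W)\in\Gamma_R(x,w;l',\gamma',N)$ satisfies $(X,f(X,W))\in\Gamma_R(x,y;l,\gamma,N)$.
\end{proof}

\subsection{Free products}

A tracial von Neumann algebra is \emph{Connes embeddable} if it has a trace-preserving embedding into an ultrapower of $\cR$. In that case each of its tuples is the limit in moments of a sequence of tuples of $N\times N$ matrices, $N=1,2,\dots$, with the same bounds on the norms. The algebras $L(\F_n)$, $1\leq n\leq\infty$, are diffuse and Connes embeddable.

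\begin{prop}\label{p:free}
Let $M=M_1*\dots*M_n$, where each $M_i$ is diffuse and Connes embeddable, and let $x_i\in M_i$ be standard semicircular elements. Then $\delta_0(x:M)=n$.
\end{prop}
\begin{proof}
Theorem~\ref{thm:main} gives $\delta_0(x:M)\leq n$. For the converse, fix a tuple $y$ in $M$, a bound $R\geq3$ for the norms of its entries, and parameters $l,\gamma$. The tuple $y$ is a $\|\cdot\|_2$-limit of its conditional expectations onto subalgebras $W^*(x,w)$, where $w=(w_1,\dots,w_n)$ and each $w_i$ is a tuple of contractions in $M_i$. By \eqref{eq:perturb} and Lemma~\ref{l:kaplansky}, there are such a $w$ and parameters $l',\gamma'$ with
\[\Gamma_R(x:w;l',\gamma',N)\subseteq\Gamma_R(x:y;l,\gamma,N)\quad\text{for all }N.\]

Choose $N\times N$ matrices $(X_i,W_i)$, of norm at most $R$, that converge in moments to $(x_i,w_i)$. After a conjugation, $X_i$ is diagonal with non-decreasing entries. Let $G_1,\dots,G_n$ be independent GUE matrices, normalized so that $\tr G_i^2$ has mean $1$. We may write $G_i=U_i\Lambda_iU_i^*$, where $\Lambda_i$ is diagonal with non-decreasing entries and the $U_i$ are independent Haar unitaries. With probability tending to $1$ we have $\|G_i\|\leq3$. The spectral distributions of $\Lambda_i$ and of $X_i$ both converge to the semicircle law, so $\|\Lambda_i-X_i\|_2\to0$ in probability. By asymptotic freeness \cite{Voi98,AGZ10}, the families $U_i(X_i,W_i)U_i^*$, $i\leq n$, jointly converge in moments to $(x,w)$, in probability. This remains true if $U_iX_iU_i^*$ is replaced by $G_i$. Hence, for large $N$, the tuple $G=(G_1,\dots,G_n)$ belongs to $\Gamma_R(x:y;l,\gamma,N)$ with probability at least $1/2$.

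Now $G$ is a Gaussian vector in a Euclidean space of dimension $a=nN^2$, with independent coordinates of variance $N^{-2}$. Since $V_a\leq(2\pi\mathrm e/a)^{a/2}$, it falls in a given ball of radius $\epsilon$ with probability at most
\[\bigl(N^2/(2\pi)\bigr)^{a/2}V_a\,\epsilon^a\leq(\mathrm e/n)^{a/2}\epsilon^a\leq(2\epsilon)^a.\]
The closed balls of radius $\epsilon$ around a maximal separated subset cover the set, so
\[\sep_\epsilon\Gamma_R(x:y;l,\gamma,N)\geq\tfrac12(2\epsilon)^{-nN^2}\]
for large $N$. Thus $\mathsf P_\epsilon(x:y)\geq n\log(1/\epsilon)-n\log2$, and $\delta_0(x:y)\geq n$.
\end{proof}

\begin{theorem}\label{thm:free}
Let $2\leq n<\infty$ and $M=M_1*\dots*M_n$, where each $M_i$ is diffuse, Connes embeddable, and has separable predual. Then:
\begin{enumerate}
\item $\bone(M)=\infty$.
\item If $x_i\in M_i$ are standard semicircular elements, then for all $\xi_1,\dots,\xi_n\in\cU$ there is a derivation $D$ of $M$ with $D(x_i)=\xi_i$.
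\end{enumerate}
In particular, $\bone(L(\F_n))=\infty$ for every $2\leq n\leq\infty$.
\end{theorem}
\begin{proof}
A free product of at least two diffuse tracial von Neumann algebras is a $\mathrm{II}_1$ factor, and a diffuse algebra contains a standard semicircular element. So (1) follows from Proposition~\ref{p:free} and Theorem~\ref{thm:dichotomy}, and (2) from Proposition~\ref{p:free} and Theorem~\ref{thm:main}. For finite $n$, the factor $L(\F_n)$ is the free product of $n$ copies of $L(\mathbb Z)$, while $L(\F_\infty)=L(\mathbb Z)*L(\F_\infty)$.
\end{proof}

Taking $\xi_i=1\otimes1$ and $\xi_j=0$ for $j\neq i$, we see that each free difference quotient extends from the polynomials in a free semicircular family to the whole von Neumann algebra that it generates.

\subsection{Existentially closed subalgebras}

A von Neumann subalgebra $M_0\subseteq M$ is \emph{existentially closed in $M$} if, given tuples $x$ in $M_0$ and $y$ in $M$, any finitely many moments of $(x,y)$ can be approximated by those of $(x,y')$, with $y'$ in $M_0$ and $\|y_i'\|\leq\|y_i\|$. This holds trivially if $M_0=M$, and also whenever $M$ lies between $M_0$ and an ultrapower of $M_0$. Because it is approximate, the hypothesis of our main theorem passes along such inclusions.

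\begin{cor}\label{c:ec}
Let $x$ be a tuple such that $W^*(x)$ is existentially closed in $M$. Then $\Delta(x:M)\geq\delta_0(x)$. If moreover $M$ is a $\mathrm{II}_1$ factor with separable predual and $\delta_0(x)>1$, then $\bone(M)=\infty$.
\end{cor}
\begin{proof}
Let $y$ be a tuple in $M$, let $R$ bound the norms of the entries of $(x,y)$, and fix $l,\gamma$. By existential closedness, \eqref{eq:perturb} holds for some $y'$ in $W^*(x)$ with entries of norm at most $R$. By Lemma~\ref{l:kaplansky}, with $w$ empty, there are then $l',\gamma'$ such that $\Gamma_R(x;l',\gamma',N)\subseteq\Gamma_R(x:y;l,\gamma,N)$ for all $N$. The sets of microstates increase with $R$, so $\mathsf P_\epsilon(x:y)\geq\mathsf P_\epsilon(x)$. Hence $\delta_0(x:M)\geq\delta_0(x)$, and Theorems~\ref{thm:main} and~\ref{thm:dichotomy} apply.
\end{proof}

In particular, $\bone(M)=\infty$ for every $\mathrm{II}_1$ factor generated by a tuple of free entropy dimension greater than one.

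\noindent\hrulefill

\section{Examples of discontinuous homomorphisms}\label{s:unitary}

In this section $M$ is a $\mathrm{II}_1$ factor with separable predual. Its unitary group $U(M)$ is Polish for the topology given by $\|\cdot\|_2$, and so is the quotient $PU(M)$ by the scalars. The formula
\[\alpha_u(\xi)=\bigl(u\otimes(u^*)\op\bigr)\xi\]
defines an action of $U(M)$ on the additive group of $\cU$. The scalars act trivially, and the action is jointly continuous because $\cU$ is a topological algebra. Hence the semidirect product $\cU\rtimes_\alpha PU(M)$, with the product topology, is a Polish group.

\begin{theorem}\label{thm:unitary}
Suppose that $\bone(M)\neq0$, as is the case for $M=L(\F_n)$ with $2\leq n\leq\infty$. Then there is a homomorphism
\[\pi\colon PU(M)\to\cU\rtimes_\alpha PU(M)\]
whose composition with the quotient map $U(M)\to PU(M)$ is discontinuous, even for the norm topology of $U(M)$. In particular, neither $U(M)$ nor $PU(M)$ has the automatic continuity property.
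\end{theorem}
\begin{proof}
By Proposition~\ref{p:extension}(2) and Fact~\ref{f:PV}, there is a derivation $D$ that is not continuous. Put $c(u)=(1\otimes(u^*)\op)D(u)$. Since $D$ is linear, $c(u)$ depends only on the class $[u]\in PU(M)$. The Leibniz rule gives $c(uv)=c(u)+\alpha_u(c(v))$, so $\pi([u])=(c(u),[u])$ is a homomorphism.

Suppose that $c$ were continuous for the norm topology. Then $D(u)=(1\otimes u\op)c(u)$ would tend to $0$ as $u\to1$ in norm. Let $(a_i)$ be a sequence of self-adjoint contractions tending to $0$ in norm, and set $u_i=(1-a_i^2)^{1/2}+\mathrm i\,a_i$. These are unitaries tending to $1$ in norm, so
\[D(a_i)=\frac{D(u_i)-D(u_i^*)}{2\mathrm i}\longrightarrow0.\]
Thus $D$ would be continuous, a contradiction.
\end{proof}

\begin{rem}
Read in the other direction, the theorem shows that automatic continuity of $U(\cR)$ would imply $\bone(\cR)=0$. We are not able to decide either statement.
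\end{rem}

\noindent\hrulefill

\end{document}
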